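\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Chat}{\widehat{\mathbb{C}}}
\newcommand{\Teich}{\mathcal{T}}
\newcommand{\Mod}{\mathcal{M}}
\newcommand{\im}{\operatorname{Im}}

\title{Criterion for mating iterates of polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that any two hyperbolic polynomials of the same degree $d\geq 2$ with connected Julia sets have mateable iterates: all but an exponentially small proportion of the $d^n-1$ ways of gluing their $n$-th iterates along external rays produce rational maps. The same holds for two postcritically finite polynomials, provided that one of them has a periodic critical point. Using rays that land together, we show that the number of exceptions can grow exponentially.
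\end{abstract}

\maketitle

\section{Introduction}

Let $P$ be a monic polynomial of degree $d\geq2$ whose filled Julia set $K_P$ is connected and locally connected. Write $\Psi_P:\C\setminus K_P\to\C\setminus\overline{\mathbb D}$ for its B\"ottcher map, tangent to the identity at infinity, and $\gamma_P(t)$ for the landing point of the external ray of angle $t\in\T:=\R/\Z$. The Julia set is the quotient of $\T$ by the relation $\gamma_P(t)=\gamma_P(t')$. For one polynomial this relation is well understood. In particular, Zeng \cite[Theorem 1.2]{Ze} proved that, in the absence of Siegel disks, two rays land together whenever their angles have the same itinerary with respect to a critical portrait. This extends the postcritically finite case treated in \cite{Po09}.

Much less is known when the relations of two polynomials are imposed on the same circle. This is the operation of \emph{mating}, introduced by Douady and Hubbard. Let $Q$ be a second polynomial of the same kind and degree. For $\varphi\in\T$ consider the space
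$$S_\varphi:=(K_P\sqcup K_Q)\big/\big(\gamma_P(t)\sim\gamma_Q(-t-\varphi),\ t\in\T\big).$$
If $(d^n-1)\varphi=0$ in $\T$, the iterates $P^n$ and $Q^n$ respect the identifications and induce a self-map of $S_\varphi$. We then call $\varphi$ a \emph{twist of level $n$}. There are $d^n-1$ such twists. The twist is \emph{mateable} if this self-map is conjugate to a rational map by a homeomorphism $S_\varphi\to\Chat$ that is conformal on the interiors of $K_P$ and $K_Q$. The classical mating is the case $n=1$, $\varphi=0$. The other twists are the classical matings of $P^n$ with the monic rotations of $Q^n$.

We are interested in two questions.
\begin{enumerate}
\item[(Q1)] Given $P$ and $Q$, is there a mateable twist?
\item[(Q2)] How many of the twists of level $n$ fail to be mateable?
\end{enumerate}

A polynomial is \emph{postcritically finite} if every critical point has a finite orbit. The untwisted quadratic case is settled by the work of Rees, Shishikura and Tan \cite{Re92,Sh00,Ta92}.

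\begin{thm}\label{thm:RST}
For two postcritically finite polynomials $z^2+c$ and $z^2+c'$, the twist $\varphi=0$ is mateable if and only if $c$ and $c'$ do not lie in conjugate limbs of the Mandelbrot set.
\end{thm}

The proof rests on a property of maps with only two critical points: every Thurston obstruction leads to a Levy cycle. This fails already for cubic polynomials. Shishikura and Tan \cite{ST00} found a hyperbolic cubic pair whose mating is a branched covering of a sphere and is nevertheless obstructed. No analogue of Theorem \ref{thm:RST} is known for general polynomials of higher degree, and the existence results concern special families; see for instance \cite{AR16,Ta97} and the survey \cite{BEK+}. Jung \cite{Ju17} and Sodr\'e \cite{So26} construct topological matings of large classes of quadratic polynomials by bounding chains of rays.

Passing to iterates is known to help in the opposite problem. Meyer \cite{Me09} showed that every sufficiently high iterate of a postcritically finite rational map whose Julia set is the sphere is a mating. Twisted matings of iterates were studied by Buff, Epstein and Koch \cite{BEK12}, who analyzed the basilica $z^2-1$ glued to itself by means of an explicit map on moduli space. Theirs is the work closest to ours.

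\subsection{Our results}
We answer (Q1) and give a power saving in (Q2), in every degree and with no assumption on the combinatorics of the pair.

\begin{thm}[Main Theorem]\label{thm:main}
Let $P$ and $Q$ be monic postcritically finite polynomials of degree $d\geq2$, at least one of which has a periodic critical point in $\C$. There are constants $C,\varepsilon>0$ such that, for every $n\geq1$, all but at most $C\,d^{(1-\varepsilon)n}$ twists of level $n$ are mateable.
\end{thm}

The theorem applies, for example, to quadratic polynomials in conjugate limbs, to a hyperbolic polynomial and its own complex conjugate, and to the pair of Shishikura and Tan. In each case the obstruction disappears after iterating and rotating.

\begin{cor}\label{cor:hyp}
The conclusion of Theorem \ref{thm:main} holds for any two monic hyperbolic polynomials of degree $d$ with connected Julia sets. Given finitely many such polynomials, for every large $n$ there is one twist of level $n$ that is mateable for all pairs of them.
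\end{cor}

We do not look for obstructions directly. Instead we consider all twists at once. Gluing $P$ and $Q$ along equipotentials produces a holomorphic map $\tau$ from the upper half-plane $\HH$ to the Teichm\"uller space of the sphere marked by the two postcritical sets. A twist $\varphi$ is mateable as soon as $\tau$ has a limit along the vertical line over $\varphi$. Theorem \ref{thm:main} is deduced from the following criterion, which also covers irrational $\varphi$.

\begin{thm}\label{thm:crit}
Let $P$ and $Q$ be as in Theorem \ref{thm:main}. There is a continuous function $\Phi:\T\to\R$ with positive integral such that $\tau(\varphi+iy)$ converges as $y\to0^+$ whenever
\begin{equation}\label{eq:crit}
\liminf_{N\to\infty}\frac1N\sum_{0\leq j<N}\Phi(d^j\varphi)>0 .
\end{equation}
The set of $\varphi\in\T$ for which \eqref{eq:crit} fails has Hausdorff dimension less than $1$.
\end{thm}

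The last section uses Zeng's criterion to produce many obstructed twists. It shows that the bound in Theorem \ref{thm:main} has the right form, and that the hypothesis cannot simply be dropped.

\begin{thm}\label{thm:sharp}
\begin{enumerate}
\item Let $P=Q$ be the quadratic polynomial whose critical point has period $5$ and whose characteristic angles are $7/31$ and $8/31$. If $12$ divides $n$, at least $2^{n/12}$ twists of level $n$ are not mateable.
\item For $P=Q=z^2-2$, no twist of any level is mateable.
\end{enumerate}
\end{thm}

Our method does not decide a prescribed twist such as $\varphi=0$, and it gives no explicit value of $\varepsilon$. It also leaves open the case where both Julia sets are dendrites. We expect that pairs of Chebyshev polynomials are the only exceptions there.

\subsection{Outline of the paper}
Section \ref{sec:gluing} constructs $\tau$ and relates its boundary values to matings. In Section \ref{sec:harmonic} we use a bounded Fatou component to control degeneration by a non-negative harmonic function. In Section \ref{sec:speed} we combine this with Thurston's contraction to show that the mean speed of $\tau$ tends to zero near the real axis. Section \ref{sec:proof} turns these two estimates on averages into an estimate along each individual vertical line, and proves Theorems \ref{thm:main} and \ref{thm:crit} and Corollary \ref{cor:hyp}. Theorem \ref{thm:sharp} is proved in Section \ref{sec:examples}.

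\section{Gluing along equipotentials}\label{sec:gluing}

The construction in this section is not new. It goes back to Milnor's slow mating; see \cite{BEK12,Ch12,PM12}. We give it in the coordinates needed later.

Let $P$ and $Q$ be monic and postcritically finite of degree $d$. Let $Z\subset K_P\sqcup K_Q$ be the disjoint union of their postcritical sets in $\C$.

If $\#Z\leq3$, one of the polynomials, say $Q$, has a single postcritical point $c$. Then $Q(w)=(w-c)^d+c$, and the map $w\mapsto\Psi_P^{-1}\big(e^{-2\pi i\varphi}/(w-c)\big)$ identifies the interior of $K_Q$ with the basin of infinity of $P$. Every twist of level $n$ is then mateable, with rational map $P^n$. The Teichm\"uller space is a point, so Theorem \ref{thm:crit} holds with $\Phi=1$. \emph{We assume from now on that $\#Z\geq4$.}

\subsection{A family of spheres}
For $u\in\HH$, let $D_P$ be the union of $K_P$ and $\{|\Psi_P|<e^{2\pi\im u}\}$, and define $D_Q$ likewise. Let $X_u$ be the Riemann sphere obtained from these two disks by identifying $z\in D_P\setminus K_P$ with $w\in D_Q\setminus K_Q$ when
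$$\Psi_P(z)\,\Psi_Q(w)=e^{-2\pi iu}.$$
Then $X_{u+1}=X_u$. The sphere $X_u$ is the disjoint union of $K_P$, $K_Q$ and an annulus, which we identify with
$$A_u=\{\zeta\in\C/\Z:\ 0<\im\zeta<\im u\}\quad\text{by}\quad \Psi_P=e^{-2\pi i\zeta},\quad\Psi_Q=e^{-2\pi i(u-\zeta)}.$$
The polynomials $P$ and $Q$ fit together to a holomorphic map $R_u:X_u\to X_{du}$ of degree $d$, which is $\zeta\mapsto d\zeta$ on the annulus.

We take $S:=X_i$ as a reference sphere. Define $f_u:S\to X_u$ to be the identity on $K_P\sqcup K_Q$, and
$$f_u(a+ib)=a+bu\qquad(a\in\R/\Z,\ 0<b<1)$$
on the annulus. Let $\mu_0$ be the Beltrami form on $S$ equal to $d\bar\zeta/d\zeta$ on $A_i$ and to zero elsewhere.

\begin{lem}\label{lem:marking}
\begin{enumerate}
\item The map $f_u$ is a quasiconformal homeomorphism with Beltrami form $\frac{1+iu}{1-iu}\,\mu_0$.
\item The branched covering $F:=f_{du}^{-1}\circ R_u\circ f_u$ of $S$ does not depend on $u$. It equals $P$ on $K_P$, $Q$ on $K_Q$, and $a+ib\mapsto da+ib$ on $A_i$. Its postcritical set is $Z$.
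\item The homeomorphism $T:=f_{i+1}:S\to S$ satisfies $f_{u+k}=f_u\circ T^k$ for $k\in\Z$.
\end{enumerate}
\end{lem}

\begin{proof}
In the plane of $P$, consider the map that is the identity on $K_P$ and is given by $a+ib\mapsto a+bu$, $b>0$, in the coordinate $\zeta$ of the basin of infinity. This is the wringing of \cite{BH88}. It is a holomorphic motion of $\C$ over $u\in\HH$ with base point $i$, hence quasiconformal by the $\lambda$-lemma \cite{MSS}. It agrees with $f_u$ near $K_P$. The same argument applies near $K_Q$, because $i-\zeta=-a+i(1-b)$ is sent to $-a+(1-b)u$. The Julia sets have zero area, and
$$2(a+bu)=(1-iu)\zeta+(1+iu)\bar\zeta .$$
This gives (1). Statements (2) and (3) follow from the formulas on the annulus, where $T(a+ib)=a+b+ib$.
\end{proof}

The map $F$ is the \emph{formal mating} of $P$ and $Q$. The customary model differs from it by sliding points along the segments $\operatorname{Re}\zeta=\mathrm{const}$, which does not change the Thurston equivalence class.

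\subsection{Boundary values and matings}
We refer to \cite{DH93} for Thurston's theory. Let $\Teich$ be the Teichm\"uller space of $(S,Z)$ with its Teichm\"uller metric, which is complete. Let $\Mod$ be the moduli space of injections $Z\to\Chat$ up to M\"obius maps, with the quotient metric. Closed balls in $\Mod$ are compact. A branched covering $G$ of $S$ with postcritical set $Z$ has a holomorphic pullback map $\sigma_G:\Teich\to\Teich$. It has a fixed point exactly when $G$ is Thurston equivalent to a rational map. We write $\sigma=\sigma_F$.

Let $\tau(u)\in\Teich$ be the class of $f_u$. By Lemma \ref{lem:marking}, the map $\tau:\HH\to\Teich$ is holomorphic and
\begin{equation}\label{eq:selfsim}
\tau(u)=\sigma(\tau(du)).
\end{equation}
Moreover, $\tau(u+1)$ is the image of $\tau(u)$ under the isometry of $\Teich$ induced by $T$. In particular, both have the same projection to $\Mod$.

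We use the following theorem of Rees and Shishikura \cite{Re92,Sh00}; see also \cite{PM12}.

\begin{thm}\label{thm:RS}
Suppose that the formal mating of two monic postcritically finite polynomials of the same degree is Thurston equivalent to a rational map $R$. Then their topological mating is conjugate to $R$ by a homeomorphism that is conformal on the interiors of the filled Julia sets.
\end{thm}

\begin{prop}\label{prop:limit}
Let $\varphi=k/(d^n-1)$ with $k\in\Z$. If $\tau(\varphi+iy)$ converges in $\Teich$ as $y\to0^+$, then $\varphi$ is mateable.
\end{prop}

\begin{proof}
Put $G:=T^k\circ F^n$. Its postcritical set is $Z$. For $u=\varphi+iy$ we have $d^nu=\varphi+id^ny+k$. By Lemma \ref{lem:marking},
$$f_{\varphi+id^ny}\circ G\circ f_u^{-1}=f_{d^nu}\circ F^n\circ f_u^{-1}$$
is holomorphic. Hence $\sigma_G$ sends $\tau(\varphi+id^ny)$ to $\tau(\varphi+iy)$. The limit is therefore fixed by $\sigma_G$, and $G$ is Thurston equivalent to a rational map.

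It remains to recognize $G$ as a formal mating. On $A_i$ it is given by $a+ib\mapsto d^na+kb+ib$. Since $k+\varphi=d^n\varphi$, the conjugate $f_{i+\varphi}\circ G\circ f_{i+\varphi}^{-1}$ is $a+ib\mapsto d^na+ib$ on $A_{i+\varphi}$. It equals $P^n$ on $K_P$ and $Q^n$ on $K_Q$.

Let $\omega=e^{2\pi i\varphi}$ and $\widetilde Q(w)=\omega\,Q^n(w/\omega)$. This polynomial is monic, and $\Psi_{\widetilde Q}(\omega w)=\omega\Psi_Q(w)$. Thus the rotation $w\mapsto\omega w$ identifies $X_{i+\varphi}$ with the reference sphere of the pair $(P^n,\widetilde Q)$, and the above conjugate of $G$ with the formal mating of this pair. As $\gamma_{\widetilde Q}(-t)=\omega\,\gamma_Q(-t-\varphi)$, the topological mating of the pair is the map induced on $S_\varphi$. Theorem \ref{thm:RS} completes the proof.
\end{proof}

\section{A harmonic bound for degeneration}\label{sec:harmonic}

In Sections \ref{sec:harmonic}--\ref{sec:proof}, the polynomials $P$ and $Q$ are as in Theorem \ref{thm:main}. By symmetry we may assume that $Q$ has a periodic critical point $c$. Then $c$ belongs to $Z$ and to the interior of $K_Q$.

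\begin{defi}
For $u\in\HH$, let $\rho(u)$ be the distance in $\Mod$ between the projections of $\tau(u)$ and $\tau(i)$.
\end{defi}

The function $\rho$ is continuous and $1$-periodic. It is large when the marked sphere $(X_u,Z)$ is close to degenerating.

Choose $r>0$ so that the closed disk $B=\{|w-c|\leq r\}$ lies in the interior of $K_Q$ and meets $Z$ only at $c$. The point is that $B$ embeds conformally in every $X_u$, however small $\im u$ may be. Let $\pi_u:X_u\to\Chat$ be the unique conformal isomorphism such that
$$\pi_u(w)=\frac1{w-c}+O(|w-c|)\qquad\text{as }w\to c\text{ in }B.$$

\begin{lem}\label{lem:bounded}
For each $x\in Z\setminus\{c\}$, the function $u\mapsto\pi_u(x)$ is holomorphic, $1$-periodic, and bounded by $2/r$ in modulus.
\end{lem}

\begin{proof}
Periodicity follows from $X_{u+1}=X_u$.

The map $\pi_u\circ f_u$ solves a Beltrami equation whose coefficient depends holomorphically on $u$ and vanishes on $B$. By the Ahlfors--Bers theorem, the solution normalized at three points depends holomorphically on $u$, and so does its $2$-jet at $c$. The M\"obius map that restores our normalization is therefore holomorphic in $u$. Hence so is $\pi_u(x)=\pi_u(f_u(x))$.

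Finally, the function $\xi\mapsto r\,\pi_u(c+r/\xi)=\xi+O(1/\xi)$ is univalent on $\{|\xi|>1\}$ and omits the value $r\pi_u(x)$. By a classical consequence of the area theorem, the values omitted by such a function have modulus at most $2$; see \cite[Chapter 1]{Pom}.
\end{proof}

\begin{prop}\label{prop:tight}
For every $\eta>0$ there is $M>0$ such that, for all $0<y\leq1$,
$$\operatorname{Leb}\{\varphi\in\T:\ \rho(\varphi+iy)>M\}\leq\eta .$$
\end{prop}

\begin{proof}
Sum over the unordered pairs of distinct points of $Z\setminus\{c\}$ to define
$$U(u):=\sum_{\{x,x'\}}\log\frac{4}{r\,|\pi_u(x)-\pi_u(x')|}.$$
Since $\pi_u$ is injective, Lemma \ref{lem:bounded} shows that each term is harmonic, $1$-periodic and non-negative on $\HH$. The mean $m(y)=\int_0^1U(\varphi+iy)\,d\varphi$ is then an affine function of $y$. It is non-negative on $(0,\infty)$, so it is non-decreasing. Thus $m(y)\leq m(1)$ for $y\leq1$. By Markov's inequality, there is $L$, independent of $y\leq 1$, such that $U(\varphi+iy)\leq L$ outside a set of $\varphi$ of measure at most $\eta$.

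If $U(u)\leq L$, then $\pi_u(c)=\infty$, while the other marked points lie in the disk of radius $2/r$ at mutual distances at least $4e^{-L}/r$. Such configurations form a compact subset of $\Mod$. Hence $\rho(u)\leq M$ for some $M=M(L)$.
\end{proof}

\section{The speed of the gluing}\label{sec:speed}

\begin{defi}
The \emph{speed} at $u\in\HH$ is
$$\delta(u):=\log d\cdot\im u\cdot\|\tau'(u)\|,$$
where $\|\cdot\|$ is the Teichm\"uller norm.
\end{defi}

Thus the path $t\mapsto\tau(\varphi+id^{-t})$ has speed $\delta(\varphi+id^{-t})$ at time $t$. The function $\delta$ is continuous and $1$-periodic. Lemma \ref{lem:marking} (1) gives $\|\tau'(u)\|\leq1/(2\im u)$, so
\begin{equation}\label{eq:speedbound}
\delta(u)\leq\log d .
\end{equation}

We need the contraction property of the pullback map. It is established in \cite[Sections 3 and 5]{DH93} for every postcritically finite branched covering with hyperbolic orbifold, obstructed or not.

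\begin{thm}[Thurston]\label{thm:contraction}
We have $\|D\sigma\|\leq1$ on $\Teich$. If the orbifold of $F$ is hyperbolic, then $\|D(\sigma^2)\|<1$ at every point, and this norm descends to a continuous function on a finite cover of $\Mod$.
\end{thm}

Our orbifold has at least four marked points, and $c$ has weight $\infty$. Its Euler characteristic is at most $2-1-3/2<0$, so it is hyperbolic.

\begin{lem}\label{lem:contract}
For all $u\in\HH$ we have $\delta(u)\leq\delta(du)$. Moreover, for each $M>0$ there is $\theta=\theta(M)\in(0,1)$ with the following properties.
\begin{enumerate}
\item If $\rho(d^2u)\leq M$, then $\delta(u)\leq\theta^2\delta(d^2u)$.
\item If $N\geq0$ and $\rho(d^ju)\leq M$ for at least $g$ indices $j\in\{1,\dots,N\}$, then
$$\delta(u)\leq\theta^{\,g-1}\,\delta(d^Nu).$$
\end{enumerate}
\end{lem}

\begin{proof}
Differentiating \eqref{eq:selfsim} gives
$$\delta(u)\leq\|D\sigma(\tau(du))\|\,\delta(du)\qquad\text{and}\qquad\delta(u)\leq\|D(\sigma^2)(\tau(d^2u))\|\,\delta(d^2u).$$
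The first inequality gives $\delta(u)\leq\delta(du)$. A closed ball in $\Mod$ has compact preimage in a finite cover. By Theorem \ref{thm:contraction}, $\|D(\sigma^2)\|$ is bounded over such a ball by a constant $\theta^2<1$. This proves (1).

In (2), at least $(g-1)/2$ of the given indices are at least $2$ and have the same parity. For each of them, apply (1) to pass from $d^ju$ to $d^{j-2}u$. At all the remaining steps use $\delta(v)\leq\delta(dv)$.
\end{proof}

For an integer $\ell\geq0$ and $\varphi\in\T$, put
$$b_\ell(\var\varphi):=\int_\ell^{\ell+1}\delta(\varphi+id^{-t})\,dt,\qquad E_\ell:=\int_\T b_\ell(\varphi)\,d\varphi .$$

\begin{prop}\label{prop:mean}
We have $E_\ell\to0$ as $\ell\to\infty$.
\end{prop}

\begin{proof}
Multiplication by $d$ preserves Lebesgue measure on $\T$. The inequality $\delta(u)\leq\delta(du)$ therefore shows that $E_\ell$ is non-increasing. Let $E\geq0$ be its limit.

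Fix $\eta>0$. Take $M$ from Proposition \ref{prop:tight} and let $\theta=\theta(M)$. By Lemma \ref{lem:contract},
$$\delta(d^2u)-\delta(u)\geq(1-\theta^2)\,\delta(d^2u)\,\mathbf 1_{\{\rho(d^2u)\leq M\}} .$$
Integrate over $u=\varphi+id^{-t}$ with $\varphi\in\T$ and $\ell+2\leq t\leq\ell+3$. Proposition \ref{prop:tight} and \eqref{eq:speedbound} give
$$E_\ell-E_{\ell+2}\geq(1-\theta^2)(E_\ell-\eta\log d).$$
Letting $\ell\to\infty$, we obtain $E\leq\eta\log d$. Since $\eta$ was arbitrary, $E=0$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

Propositions \ref{prop:tight} and \ref{prop:mean} are statements about Lebesgue measure, whereas the twists form a countable set. To bridge the gap, we follow the vertical lines over all the points $d^j\varphi$ at the same time. Each line along which $\tau$ stays in a bounded part of $\Mod$ slows down the lines of smaller index. Consequently the total distance traveled along such lines is small, and few of them can leave the bounded part.

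We fix the constants in the following order.
\begin{itemize}
\item $M$ is given by Proposition \ref{prop:tight} with $\eta=1/2$.
\item $\theta:=\theta(M+2)$ is given by Lemma \ref{lem:contract}, and $C_0:=\sum_{g\geq0}\theta^{\,g-1}$.
\item $\ell$ is an integer with $C_0E_\ell<1/2$, which exists by Proposition \ref{prop:mean}.
\end{itemize}
Let $\chi:[0,\infty)\to[0,1]$ be continuous, equal to $1$ on $[0,M]$ and to $0$ on $[M+1,\infty)$. Define
$$\Phi(\varphi):=\chi\big(\rho(\varphi+id^{-\ell})\big)-C_0\,b_\ell(\varphi),\qquad\Phi_N(\varphi):=\sum_{0\leq j<N}\Phi(d^j\varphi).$$
The function $\Phi$ is continuous on $\T$, and $\int_\T\Phi\geq1/2-C_0E_\ell>0$.

\begin{prop}\label{prop:key}
For every $\varphi\in\R$, every integer $N\geq1$, and $N+\ell-1\leq t<N+\ell$,
$$\delta(\varphi+id^{-t})\leq\theta^{\,\Phi_N(\varphi)-2}\,\log d .$$
\end{prop}

\begin{proof}
For integers $j\geq0$ and real $s$, put $u_j(s):=d^j(\varphi+id^{-s})$. The path $s\mapsto\tau(u_j(s))$ has speed $\delta(u_j(s))$.

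We say that the index $j$ is \emph{admitted} if $\rho(u_j(j+\ell))\leq M+1$. An admitted index $j$ is \emph{active at time $s$} if
$$s\geq j+\ell\qquad\text{and}\qquad\int_{j+\ell}^{s}\delta(u_j(s'))\,ds'<1 .$$
In that case $\rho(u_j(s))\leq M+2$. Since $u_j(j+\ell)=d^j\varphi+id^{-\ell}$, the number of admitted indices $j<N$ is at least
\begin{equation}\label{eq:admitted}
\sum_{0\leq j<N}\chi\big(\rho(d^j\varphi+id^{-\ell})\big).
\end{equation}

Let $m\geq0$ be an integer and $m+\ell\leq s<m+\ell+1$. All indices active at time $s$ are at most $m$. Suppose that $j$ is active and that exactly $g$ active indices are larger than $j$. We have $u_{j'}(s)=d^{j'-j}u_j(s)$ for $j'\geq j$, so Lemma \ref{lem:contract} (2) gives
$$\delta(u_j(s))\leq\theta^{\,g-1}\,\delta(u_m(s)).$$
Distinct active indices have distinct values of $g$. Therefore
$$\sum_{j\text{ active at time }s}\delta(u_j(s))\leq C_0\,\delta(u_m(s)).$$
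The integral of $\delta(u_m(s))$ over $m+\ell\leq s<m+\ell+1$ is $b_\ell(d^m\varphi)$. Summing over $m<N$, we obtain
\begin{equation}\label{eq:budget}
\int_\ell^{N+\ell}\sum_{j\text{ active at time }s}\delta(u_j(s))\,ds\ \leq\ C_0\sum_{0\leq m<N}b_\ell(d^m\varphi).
\end{equation}

Now let $t$ be as in the statement, so that $j+\ell\leq t$ for all $j<N$. An admitted index $j<N$ that is not active at time $t$ has traveled length $1$ while it was active. It thus contributes $1$ to the left side of \eqref{eq:budget}, and the number of such indices is at most the right side. Subtracting this from \eqref{eq:admitted}, we find that at least $\Phi_N(\varphi)$ indices $j<N$ are active at time $t$. At least $\Phi_N(\varphi)-1$ of them are positive. The proposition follows from Lemma \ref{lem:contract} (2), applied to $u_0(t)$, together with \eqref{eq:speedbound}.
\end{proof}

It remains to count the angles for which $\Phi_N$ is small. We use the bounded differences inequality \cite{McD}. Suppose that $Y$ is a function of $q$ independent random variables, and that changing one variable changes $Y$ by at most $D$. Then, for $\lambda>0$,
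$$\mathbb P\,(Y\leq\mathbb EY-\lambda)\leq\exp\big(-2\lambda^2/(qD^2)\big).$$

\begin{lem}\label{lem:count}
There are $\kappa,c_0>0$ and an integer $p\geq1$ such that the following hold for all $N\geq p$.
\begin{enumerate}
\item The set $\{\varphi\in\T:\ \Phi_N(\varphi)\leq\kappa N/2\}$ is covered by at most $e^{-c_0N}d^{N+p-1}$ intervals of length $d^{-(N+p-1)}$.
\item At most $e^{-c_0N}d^N$ twists $\varphi$ of level $N$ satisfy $\Phi_N(\varphi)\leq0$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $\Phi$ is continuous with positive integral, there is a function $\Phi^*\leq\Phi$ that depends only on the first $p$ digits in base $d$ and has integral $\kappa>0$. Put $D=2p\sup|\Phi^*|$ and $c_0=\kappa^2/(4D^2)$. Let $Y=\sum_{0\leq j<N}\Phi^*(d^j\varphi)$, so that $Y\leq\Phi_N(\varphi)$.

For (1), $Y$ is a function of the first $N+p-1\leq2N$ digits of $\varphi$. For independent uniform digits its mean is $\kappa N$. Changing one digit affects at most $p$ terms, so it changes $Y$ by at most $D$. Apply the inequality with $\lambda=\kappa N/2$.

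For (2), the twists of level $N$ are the numbers whose expansion repeats a word of length $N$, the word consisting only of the digit $d-1$ being omitted. Regard $Y$ as a function of this word, read cyclically. Since $N\geq p$, the mean of $Y$ over all $d^N$ words is again $\kappa N$. Changing one letter changes $Y$ by at most $D$. Apply the inequality with $\lambda=\kappa N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:crit}]
Assume \eqref{eq:crit}. By Proposition \ref{prop:key}, the speed of the path $t\mapsto\tau(\varphi+id^{-t})$ decays exponentially as $t\to\infty$. The path therefore has finite length on $[0,\infty)$, and it converges because $\Teich$ is complete.

If \eqref{eq:crit} fails, then $\Phi_N(\varphi)\leq\kappa N/2$ for infinitely many $N$. By Lemma \ref{lem:count} (1), the set of such $\varphi$ has Hausdorff dimension at most $\max\{0,\,1-c_0/\log d\}<1$.
\end{proof}

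\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\varphi$ be a twist of level $n$. The sequence $\Phi(d^j\varphi)$ has period $n$, so \eqref{eq:crit} holds as soon as $\Phi_n(\varphi)>0$. In that case $\varphi$ is mateable, by Theorem \ref{thm:crit} and Proposition \ref{prop:limit}. For $n\geq p$, Lemma \ref{lem:count} (2) leaves at most $e^{-c_0n}d^n$ other twists. Take $\varepsilon=c_0/\log d$, and choose $C$ large enough to cover the levels $n<p$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hyp}]
We use the standard surgery. After a translation, $P$ is monic and centered. Its hyperbolic component contains a postcritically finite polynomial $P_0$ \cite{Mi12}, which necessarily has a periodic critical point in $\C$. By stability within the component \cite{MSS}, there is a quasiconformal homeomorphism $\xi_P$ of $\C$ that sends $K_{P_0}$ onto $K_P$, conjugates $P_0$ to $P$ near the Julia set, and satisfies $\xi_P\circ\gamma_{P_0}=\gamma_P$. Define $Q_0$ and $\xi_Q$ in the same way.

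Let $\varphi$ be a mateable twist of level $n$ for $(P_0,Q_0)$, with rational map $R_0$. The maps $\xi_P$ and $\xi_Q$ identify the spaces $S_\varphi$ of the two pairs. We obtain a homeomorphism $h$ from the space $S_\varphi$ of $(P,Q)$ onto $\Chat$, which is quasiconformal on the interiors of $K_P$ and $K_Q$.

The homeomorphism $h$ conjugates the map induced by $P^n$ and $Q^n$ to a map $R_1$. This map equals $R_0$ outside a compact subset of the Fatou set of $R_0$, and it is quasiregular on that Fatou set. Hence $R_1$ is quasiregular. Consider the conformal structure that is the push-forward of the standard one by $h$ on the images of the two interiors, and is standard elsewhere. It has bounded dilatation and is invariant under $R_1$. Straightening it turns $R_1$ into a rational map and makes $h$ conformal on the interiors. Thus $\varphi$ is mateable for $(P,Q)$, and the first assertion follows from Theorem \ref{thm:main}.

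For finitely many pairs, the exceptional twists together number $o(d^n)$. This gives the second assertion.
\end{proof}

\section{Obstructed twists from rays landing together}\label{sec:examples}

We now prove Theorem \ref{thm:sharp}. When a polynomial is glued to itself, each pair of periodic rays with a common landing point obstructs one twist.

\begin{lem}\label{lem:loop}
Let $x\neq y$ in $\T$ be fixed by multiplication by $d^n$, and suppose that $\gamma_P(x)=\gamma_P(y)$. Then $\varphi=-x-y$ is a twist of level $n$ that is not mateable for the pair $(P,P)$.
\end{lem}

\begin{proof}
The rays of angles $x$ and $y$ in the first copy are joined to the rays of angles $y$ and $x$ in the second. Together with their two landing points they form a closed curve in the sphere of the formal mating, and this curve is collapsed to a point in $S_\varphi$. By a result of Epstein \cite[Proposition 4.12]{PM12}, the topological mating is not a sphere if a ray equivalence class contains a closed curve.
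\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
(1) The two halves $7/62$ and $19/31$ of the characteristic angle $7/31$ form a critical portrait of $P$; see \cite[Section 6]{Ze}. They divide $\T$ into the open arc $I_1=(7/62,19/31)$ and the complementary open arc $I_0$. By \cite[Theorem 1.2]{Ze}, two rays land together if, under every iterate of the doubling map, their angles lie in the same one of these two arcs.

The contractions
$$g_3(x,y)=\Big(\frac{1+x}8,\frac{2+y}8\Big),\qquad g_4(x,y)=\Big(\frac{3+x}{16},\frac{4+y}{16}\Big)$$
map the rectangle $\Lambda=[1/7,1/5]\times[4/15,2/7]$ into itself. For $(x,y)\in\Lambda$, doubling both coordinates modulo $1$ gives
\begin{align*}
g_3(x,y)&\mapsto\Big(\frac{1+x}4,\frac{2+y}4\Big)\mapsto\Big(\frac{1+x}2,\frac y2\Big)\mapsto(x,y),\\
g_4(x,y)&\mapsto\Big(\frac{3+x}8,\frac{4+y}8\Big)\mapsto\Big(\frac{3+x}4,\frac y4\Big)\mapsto\Big(\frac{1+x}2,\frac y2\Big)\mapsto(x,y).
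\end{align*}
The pair $\big(\frac{3+x}4,\frac y4\big)$ lies in $[11/14,4/5]\times[1/15,1/14]$, so both of its coordinates are in $I_0$. All the other coordinates displayed lie in $[2/15,3/5]\subset I_1$.

Let $n=12m$. Consider the $2^m$ compositions of $m$ factors, each equal to $g_3^4$ or $g_4^3$. Each composition has a fixed point $(x,y)\in\Lambda$. The angles $x$ and $y$ are distinct and are fixed by multiplication by $2^n$. By the computation above they have the same itinerary, so $\gamma_P(x)=\gamma_P(y)$. Lemma \ref{lem:loop} shows that the twist $-x-y$ is not mateable.

These twists are distinct. Indeed, the sum $s=x+y$ lies in $[2/5,1/2]$, and $g_3$ and $g_4$ act on it by $s\mapsto(3+s)/8$ and $s\mapsto(7+s)/16$. These two maps send $[2/5,1/2]$ injectively onto disjoint subintervals. Hence $s$ determines the sequence of factors.

(2) For $P=z^2-2$ we have $K_P=[-2,2]$, and $\gamma_P(t)=\gamma_P(t')$ if and only if $t'=\pm t$. So $S_\varphi$ is the quotient of $\T$ by the group generated by the reflections $t\mapsto-t$ and $t\mapsto-t-2\varphi$. Every twist is rational, so this is a finite dihedral group. The quotient is then an arc, not a sphere.
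\end{proof}

\end{document}
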